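\documentclass[reqno,11pt]{amsproc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\dv}{\operatorname{div}}

\title[Complex coacervation]{Complex Coacervation: a First-Order Phase Transition in Solutions of Oppositely Charged Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a solution of polycations, polyanions and salt in $\R^3$. The chains have $N$ charged beads, joined by bonds of Kac type with scaling parameter $\ga$. The beads interact through the Coulomb force and a soft repulsion. We prove that, for small but fixed $\ga$ and suitable salt activities, the density of polymers jumps as a function of their activity. This holds at any strength of the Coulomb interaction when $N$ is large, and for every $N\ge3$ when the interaction is strong. As $\ga\to0$, the transition point and the two densities converge to those given by the Voorn--Overbeek free energy, with the Debye--H\"uckel term replaced by the exact excess free energy of the electrolyte. The proof is a contour argument which uses neither cluster expansions nor reflection positivity.
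\end{abstract}
\maketitle

\section{Introduction}

A solution containing polycations and polyanions often separates into two liquids, one rich and one poor in polymers. This phenomenon, called complex coacervation since \cite{BK}, is one of the basic phase transitions of soft matter. It is also a mechanism for the formation of droplets in living cells; see \cite{SP} for a review.

The classical explanation is due to Overbeek and Voorn \cite{OV}. Correlations between charges at density $\rho$ contribute to the free energy the concave Debye--H\"uckel term $-\mathrm{const}\,\rho^{3/2}$. In a weakly coupled electrolyte the entropy $\rho\log\rho$ restores convexity. Tying the charges into chains of length $N$ divides this entropy by $N$, and convexity is lost. The theory has been refined by means of the random phase approximation and its extensions \cite{BE,CJ}, and the transition is seen in field-theoretic simulations of chains with Coulomb interaction and soft excluded volume \cite{LPF,DF}. To our knowledge it has not been proved to occur in any continuum model of such a solution.

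Rigorous work on classical Coulomb fluids has established the thermodynamic limit \cite{LL}, Debye screening \cite{BF} and the Debye--H\"uckel law \cite{K}. On the lattice, reflection positivity gives a transition to an ordered arrangement of the charges \cite{FILS}. For continuum fluids with integrable interactions, phase transitions were first obtained with the help of a symmetry \cite{Ru}, and then by Lebowitz, Mazel and Presutti \cite{LMP} with two- and four-body Kac potentials. Recent results cover a boxed version of the Kac pair potential \cite{HJLP}, saturated interactions \cite{DR}, and a specially constructed radial potential with integrable algebraic decay \cite{OAI}.

In this paper we prove that coacervation occurs for bead--spring chains with smeared charges, soft excluded volume and added salt. The Coulomb potential is not truncated, and there is no other attraction between molecules. Our small parameter is the inverse length $\ga$ of the bonds. One may think of weakly charged polymers, whose charges are separated by long ideal spacers. We first show, in the spirit of Lebowitz and Penrose \cite{LP}, that the Voorn--Overbeek picture becomes exact as $\ga\to0$. We then prove that the transition is already present at $\ga>0$.

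Two features put the model outside the reach of the results just quoted.
\begin{itemize}
\item The Coulomb potential is not integrable. Changing a configuration near a contour changes the electric field everywhere.
\item The transition is due to correlations at short distances. The local equilibrium states are those of an interacting electrolyte, for which we assume no expansion and no decay of correlations.
\end{itemize}
We deal with the first point by including the electric field in the configuration and screening it with salt ions. The comparison of grounded and insulated domains is borrowed from Sandier and Serfaty \cite{SS} and Armstrong and Serfaty \cite{AS}, and the use of sign reversal goes back to Griffiths \cite{G}. For the second point, we estimate the finite volume corrections to the pressure by Shearer's entropy inequality and a gluing construction. Phase indicators and contours are defined on several scales, as in the Pirogov--Sinai theory of Kac models \cite{LMP,GM}. The induction on the volume is modelled on that of Zahradn\'{\i}k \cite{Z}.

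The result concerns thermodynamic functions: we do not construct infinite volume Gibbs states. Hard cores, the salt-free solution and bonds of the size of a bead are not covered.

Section 2 contains the model and the theorems. Section 3 sets up the coarse grained description, and Section 4 reduces the main theorem to four estimates. These are proved in Sections 5, 6 and 7. Appendix A is devoted to the mean field theory and Appendix B to screening.

\section{Model and main results}

{\bf Beads:} A bead is a pair $(x,\sigma)\in\R^3\times\{\pm1\}$. Let $\varphi$ be a continuous radial probability density, supported in the unit ball, with $\varphi(0)>0$. A finite configuration $X$ of beads has charge and number densities
\[
q_X=\sum_{(x,\sigma)\in X}\sigma\,\varphi(\cdot-x),\qquad
\varrho_X=\sum_{(x,\sigma)\in X}\varphi(\cdot-x).
\]
Its energy, divided by the temperature, is
\begin{equation}\label{H}
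H(X)=\frac\lambda2\iint\frac{q_X(x)q_X(y)}{4\pi|x-y|}\,dx\,dy+\frac u2\int\varrho_X^2,\qquad\lambda,u>0 .
\end{equation}
Thus $\lambda/4\pi$ is the Bjerrum length. The self-energies in \eqref{H} only rescale the activities. We recall that the first term is the minimum of $\frac\lambda2\int|E|^2$ over the fields with $\dv E=q_X$. The minimizer is denoted by $E_X$.

\medskip
{\bf Kac bonds:} Let $J$ be a continuous even probability density, supported in the unit ball, with $J(0)>0$. Put $J_\ga(x)=\ga^3J(\ga x)$ and fix $N\ge2$. A chain is a sequence of $N$ beads of equal sign and has weight $z\prod_{j<N}J_\ga(x_{j+1}-x_j)$. A salt ion is a single bead and has weight $s$. The partition function is
\[
Z_\La=\int_\La dX\;W(X)e^{-H(X)},\qquad
\int_\La dX=\sum_{m\ge0}\frac1{m!}\sum_{\sigma_1,\dots,\sigma_m}\int_{\La^m}dx_1\cdots dx_m,
\]
where $W(X)$ is the sum, over all divisions of $X$ into chains and salt ions, of the product of their weights. The Gibbs measure is denoted by $\mu_\La$.

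Beads at distance larger than $2$ do not repel through the second term of \eqref{H}. The Coulomb interaction between two boxes has mean zero when the signs in one of them are reversed at random. By Jensen's inequality, $Z_\La$ is therefore supermultiplicative for boxes at distance $2$. Since $H\ge0$, the pressure
\[
p_\ga(z,s)=\lim_{Q}|Q|^{-1}\log Z_Q
\]
exists along growing cubes. It is convex in $\log z$, and $z\partial_zp_\ga$ is the density of chains.

\medskip
{\bf Mean field:} Let $p_0(\zeta)=p_\ga(0,\zeta)$ be the pressure of the electrolyte without chains, which does not depend on $\ga$. Its free energy and excess free energy, at density $\rho$ of each sign, are
\[
f(\rho)=\sup_{\zeta>0}\{2\rho\log\zeta-p_0(\zeta)\},\qquad F(\rho)=f(\rho)-2\rho(\log\rho-1).
\]
We have $0<p_0(\zeta)\le2\zeta$, and supermultiplicativity shows that $p_0(\zeta)/\log\zeta\to\infty$ as $\zeta\to\infty$. Hence $F$ is finite, continuous and nonnegative on $[0,\infty)$.

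An ideal mixture of chains and salt ions of one sign, with bead density $\rho$, has free energy
\[
I(\rho)=\sup_{w>0}\{\rho\log w-sw-zw^N\}.
\]
The supremum is attained at the solution $w(\rho)$ of $sw+Nzw^N=\rho$, and the densities of salt and chains are $sw$ and $zw^N$. We define
\begin{equation}\label{g}
g(\rho)=2I(\rho)+F(\rho),\qquad P(z,s)=-\min_{\rho\ge0}g(\rho).
\end{equation}
This is the free energy of \cite{OV}, with the exact $F$ in place of its approximation by the Debye--H\"uckel and solvent terms. Since $P(z,s)\ge p_0(s)>0=-g(0)$, all minimizers are positive.

\medskip
{\bf Main results:}

\begin{thm}\label{main}
Suppose that for some $z^*,s>0$ the function $g$ has exactly two minimizers $\rho_1<\rho_2$. Put $w_i=w(\rho_i)$ and $\eta_i=2z^*w_i^N$. Then for every sufficiently small $\ga>0$ there is an activity $z_\ga$ at which $p_\ga(\cdot,s)$ is not differentiable. As $\ga\to0$, $z_\ga$ tends to $z^*$, and the left and right values of $z\partial_zp_\ga$ at $z_\ga$ tend to $\eta_1$ and $\eta_2$.
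\end{thm}

\begin{thm}\label{mf}
Let $u>0$, and assume one of the following:
\begin{itemize}
\item[(a)] $\lambda>0$ is arbitrary and $N\ge N_0(\lambda,u)$;
\item[(b)] $N\ge3$ is arbitrary and $\lambda\ge\lambda_0(u)$.
\end{itemize}
Then there is $s_0>0$ such that, for all but countably many $s\in(0,s_0)$, the hypothesis of Theorem \ref{main} holds for some $z^*$.
\end{thm}

Along the way we obtain the mean field limit, with no restriction on the parameters.

\begin{thm}\label{LPthm}
For all $z,s>0$, $\ \lim_{\ga\to0}p_\ga(z,s)=P(z,s)$.
\end{thm}

\section{Scales, phase indicators and contours}

We fix $s$ and $z^*$, put $P^*=P(z^*,s)$, and let $z\to z^*$ as $\ga\to0$. The letters $c,C$ denote positive constants which depend only on $N,\lambda,u,\varphi,J,s,z^*$. Two further parameters appear below, a small $\delta>0$ and a large integer $R$. We choose first $\delta$, then $R$, then $\ga$. The symbol $o(1)$ refers to $\ga\to0$ and is uniform in regions and configurations.

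Choose $\kappa>0$ such that $J(x)>0$ for $|x|\le3\kappa$, and set
\[
M=\lfloor\log\ga^{-1}\rfloor,\qquad\ell=\lfloor\kappa/(\ga M)\rfloor,\qquad r=M\ell,\qquad L=Rr,\qquad S=L^2r.
\]
We divide $\R^3$ into \emph{cells} of side $\ell$, grouped into \emph{bricks} of side $r$, grouped in turn into \emph{blocks} of side $L$. A \emph{region} is a finite union of cells, and a \emph{domain} is a finite union of blocks. The number of blocks in a domain $\La$ is $\#\La$. The number $S$ is the order of magnitude of the cost of an interface across a block.

\medskip
{\bf Types and states:} The \emph{type} of a chain is $\tau=(\sigma;\al_1,\dots,\al_N)$, where $\al_j$ is the cell of its $j$-th bead. The type of a salt ion is $\tau=(\sigma;\al_1)$. We write $|\tau|=N$ or $1$ accordingly, and set
\[
a_\tau=z\ell^{3N}\sup_{x_j\in\al_j}\prod_{j<N}J_\ga(x_{j+1}-x_j)\quad\text{for chains},\qquad a_\tau=s\ell^3\quad\text{for salt}.
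\]
Only types with $a_\tau>0$ are kept. The pair $(\tau,j)$ is a \emph{slot} lying in $\al_j$, and $\sum_{\tau\in\al}$ means the sum over the slots in $\al$. The cells of one type are within lattice distance $K=\lceil N/(\ga\ell)\rceil+N\le CM$ of each other, lattice distances being taken in the maximum norm. A cell therefore contains at most $CM^{3N}$ slots. By convergence of Riemann sums, the $a_\tau$ of its chain slots of a given sign add up to $N\hat z\ell^3$, with $\hat z=z+o(1)$.

The weight of a chain of type $\tau$ is $\ell^{-3N}a_\tau\theta$, where $0\le\theta\le1$ depends on the positions. Since $J$ is uniformly continuous, the chain types can be divided into \emph{regular} ones, for which $\theta=1-o(1)$ at all positions, and the others, whose $a_\tau$ add up to $o(\ell^3)$ in each cell. Indeed, if the oscillation of $\prod_jJ(\ga x_{j+1}-\ga x_j)$ on products of cells is at most $\epsilon_\ga\to0$, we call a type regular when the supremum of this function exceeds $\sqrt{\epsilon_\ga}$.

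A \emph{state} in a region $\La$ consists of:
\begin{itemize}
\item a count $n_\tau\ge0$ for each type with a slot in $\La$;
\item for each slot $(\tau,j)$ in $\La$, $n_\tau$ numbered beads in $\al_j$ with the sign of $\tau$; all these beads form a configuration $X$;
\item an \emph{admissible} field, namely $E\in L^2(\La;\R^3)$ with $\dv E=q_X$ at distance larger than $1$ from $\La^c$.
\end{itemize}
For $A\subset\La$ put $\cE(A)=\frac12\int_A(\lambda|E|^2+u\varrho_X^2)$. For a nonnegative function $G$ of the state, define
\begin{equation}\label{Xi}
\Xi_\La[G]=\sum_n\;\prod_{(\tau,j)\text{ in }\La}\Big(\frac{a_\tau^{n_\tau}}{n_\tau!}\Big)^{1/|\tau|}\;\Ex\Big[\prod\theta\;\sup_E\,G\,e^{-\cE(\La)}\Big].
\end{equation}
Here $\Ex$ places the beads independently and uniformly in their cells, and is read as an upper integral if necessary. The product of the $\theta$'s is over the chains which have all their slots in $\La$. We write $\Xi_\La=\Xi_\La[1]$, and identify events with their indicators.

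If we keep only the types contained in $\La$, and replace the supremum by $e^{-H(X)}$, we obtain $Z_\La$. Hence, evaluating $G$ at the field $E_X$, we have the first of the bounds
\begin{equation}\label{basic}
Z_\La\,\mu_\La(G)\le\Xi_\La[G],\qquad\Xi_\La[e^{\cE(\La)}]\le e^{C|\La|}.
\end{equation}
The second follows from $a^n/n!\le2^{-n}e^{2a}$.

A state restricts to any smaller region. Restriction preserves the counts. It changes $\cE$ only in the cells along the cut, where it can only decrease it. For disjoint regions, and functions $G,G'$ of the two restrictions, we thus have
\begin{equation}\label{cut}
\Xi_{\La\cup\La'}[GG']\le\Xi_\La[G]\;\Xi_{\La'}[G'].
\end{equation}

\medskip
{\bf Phase indicators:} Assume now the hypothesis of Theorem \ref{main}. For $i=1,2$ let $\nu^i_\tau=a_\tau w_i^{|\tau|}$, with $a_\tau$ computed at $z^*$. Let $m_\al=m_\al^++m_\al^-$ be the number of beads in the cell $\al$, and put
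\[
D_i(\al)=\log\Big(e+\frac{m_\al}{\ell^3}\Big)\sum_{\tau\in\al}|n_\tau-\nu_\tau^i|,\qquad
\cN(\al)=\frac1N\sum_{\tau\in\al,\;|\tau|=N}n_\tau .
\]
Functions of a cell are extended additively to regions. The summand in \eqref{Xi} depends on $z$ only through the factor $z^{\cN(\La)}$, and
\begin{equation}\label{DN}
D_1(\al)+D_2(\al)\ge c\ell^3,\qquad|\cN(\al)-\eta_i\ell^3|\le D_i(\al)+o(\ell^3).
\end{equation}
By \eqref{basic} we can fix $C_0$ so that $\Xi_\Delta[\cE(\Delta)>C_0L^3]\le e^{-L^3}$ for a block $\Delta$. The phase indicator is
\[
\Theta(\Delta)=\begin{cases}i&\text{if }D_i(\Delta)\le\delta L^3\text{ and }\cE(\Delta)\le C_0L^3,\quad i=1,2,\\0&\text{otherwise.}\end{cases}
\]
It is well defined for small $\delta$, by \eqref{DN}.

\medskip
{\bf Contours:} Two blocks are neighbours if their closures meet, and connectedness refers to this relation. Let $\partial\La$ be the set of blocks of a domain $\La$ which have a neighbour outside $\La$. We shall consider states in which either $\Theta$ is constant and nonzero on $\partial\La$, or $\La$ is a cube.

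A block is \emph{correct} if $\Theta$ has the same nonzero value on it and on its neighbours in $\La$. A \emph{contour} $\Ga$ is a connected component of the set of incorrect blocks. The union of $\Ga$ and of the bounded components of its complement is denoted by $V(\Ga)$. A contour is \emph{external} if it lies in $V(\Ga')$ for no other contour $\Ga'$. We put
\[
Z^i_\La[G]=\Xi_\La\big[G;\ \Theta=i\text{ on }\partial\La,\ V(\Ga)\subset\La\text{ for all contours }\Ga\big],\qquad Z^i_\La=Z^i_\La[1].
\]

We use three standard facts about the cubic lattice; see \cite[Ch.~7 and App.~B]{FV} and \cite{T}. If a finite set and its complement are both connected, then its inner and outer boundaries are connected. There are at most $C^k$ connected sets of $k$ sites containing a given site. Finally, a finite set $A$ has at least $c(\#A)^{2/3}$ boundary faces. The same bound holds for the faces interior to a box of aspect ratio at most $2$, if $A$ fills at most half of the box.

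A \emph{domino} is a pair of blocks with a common face. A \emph{defect} is either a block with $\cE>C_0L^3$, or a block or domino $U$ with $\min_iD_i(U)>\delta L^3$. Among any incorrect block and its neighbours there is a block with $\Theta=0$, or a domino carrying both values $1$ and $2$. By \eqref{DN} this is a defect, and it lies in the same contour. Consequently a union $\Ga$ of contours contains at least $c\#\Ga$ disjoint defects.

\section{Main steps of the proof}

We list here the four estimates on which Theorem \ref{main} rests, and then deduce the theorem from them. The first one measures the cost of a departure from mean field equilibrium.

\begin{prop}\label{excess}
There is a function $\Psi(\al)\ge0$ of the counts in the cell $\al$ with the following properties, for $\ga$ small enough.
\begin{itemize}
\item[(a)] $\Xi_\La[e^{\Psi(\La)/2}]\le\exp\{(P^*+o(1))|\La|\}$ for every region $\La$.
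\item[(b)] $D_i(\al)\le C(\ell^3+\Psi(\al))$. For each fixed $\eps>0$, $\ \min_iD_i(\al)\le\eps\ell^3+C_\eps\Psi(\al)$.
\item[(c)] If $R\ge R(\delta)$ and $U$ is a block or a domino with $\min_iD_i(U)>\delta L^3$, then $\Psi(U)\ge c\,\delta^{2/3}S$.
\end{itemize}
\end{prop}

The one-sided derivatives of $P$ with respect to $\log z$ at $z^*$ are $\eta_1$ and $\eta_2$. By Theorem \ref{LPthm} and convexity there are activities $z_1\le z_2$, both tending to $z^*$, at which $p_\ga$ has the subgradients
\begin{equation}\label{zi}
\eta_1+3\delta\quad\text{and}\quad\eta_2-3\delta
\end{equation}
respectively, as a function of $\log z$. From now on $z$ lies in a neighbourhood of $[z_1,z_2]$ which shrinks to $z^*$. We write $p=p_\ga(z,s)$, so that $p=P^*+o(1)$.

The second estimate bounds the finite volume corrections to the pressure, for domains of any shape.

\begin{thm}\label{surface}
For every region, $\Xi_\La\ge e^{p|\La|}$. At $z=z_i$, for every domain,
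\[
Z^i_\La\le\exp\{p|\La|+C\delta S\,\#\partial\La\}.
\]
\end{thm}

The correction is of order $\delta S$ per boundary block, whereas a defect costs $\delta^{2/3}S$. This difference of exponents allows us to extend the bound to the whole interval $[z_1,z_2]$, for both phases at once.

\begin{thm}\label{stable}
There is a constant $C_2$ such that, for $z\in[z_1,z_2]$, $i=1,2$ and every domain $\La$,
\[
Z^i_\La\le\cU_\La:=\exp\{p|\La|+C_2\delta S\,\#\partial\La\}.
\]
Moreover, for each fixed $\eps>0$ and $\ga$ small enough,
\begin{equation}\label{impure}
Z^i_\La[\Theta\ne i\text{ on at least }\eps\#\La\text{ blocks}]\le\cU_\La\exp\{-c\,\eps\,\delta^{2/3}S(\#\La)^{2/3}\}.
\end{equation}
\end{thm}

The last estimate excludes intermediate densities.

\begin{thm}\label{gap}
Let $z\in[z_1,z_2]$, and let $Q$ be a cube of $n^3$ blocks. Then $\Xi_Q\le\exp\{p|Q|+CSn^2\}$, and
\[
\lim_{n\to\infty}e^{-p|Q|}\;\Xi_Q\Big[\min_i\Big|\frac{\cN(Q)}{|Q|}-\eta_i\Big|>C\delta^{1/6}\Big]=0.
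\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $p_\ga$ is differentiable at some $z\in(z_1,z_2)$, and put $\eta=z\partial_zp_\ga$. We use the exponential Chebyshev inequality, together with the first bound of Theorem \ref{gap} at activities near $z$. It shows that the weight in $\Xi_Q$ of the event $|\cN(Q)/|Q|-\eta|>\delta$ is negligible compared with $e^{p|Q|}$. Since $\Xi_Q\ge e^{p|Q|}$, the second bound of Theorem \ref{gap} forces $\eta$ to be within $C\delta^{1/6}$ of $\eta_1$ or $\eta_2$.

For $z<z_1$ the density is at most $\eta_1+3\delta$, and for $z>z_2$ it is at least $\eta_2-3\delta$. Being monotone, it must jump over the interval $(\eta_1+C\delta^{1/6},\eta_2-C\delta^{1/6})$ at some $z_\ga\in[z_1,z_2]$. For small $\delta$ this is the only point at which $(\eta_1+\eta_2)/2$ is a subgradient, so it does not depend on $\delta$. By Theorem \ref{LPthm} and convexity, the jump is contained in $[\eta_1-o(1),\eta_2+o(1)]$. As $\delta$ can be taken arbitrarily small, the theorem follows.
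\end{proof}

\section{Coarse graining and mean field limit}

\subsection{Free energy of a cell}
For a cell $\al$ containing $m^\pm$ beads of sign $\pm$, define
\[
F_\ell(m^+,m^-)=-\ell^{-3}\log\Ex\sup_Ee^{-\cE(\al)}\ \ge0,
\]
where $E$ is admissible in $\al$.

\begin{lemma}\label{cell}
Let $\ell\to\infty$ and $m^\pm/\ell^3\to\rho^\pm<\infty$. If $\rho^+=\rho^-=\rho$, then $\liminf F_\ell\ge F(\rho)$. If $\rho^+\ne\rho^-$, then $F_\ell\to\infty$.
\end{lemma}

\begin{proof}
We first show that, for fixed $\zeta>0$,
\begin{equation}\label{grounded}
\int_\al dX\,\zeta^{|X|}\sup_Ee^{-\cE(\al)}\le\exp\{p_0(\zeta)\ell^3+o(\ell^3)\}.
\end{equation}
Fields with $\cE(\al)>\ell^{13/4}$ contribute at most $\exp\{2\zeta\ell^3-\ell^{13/4}\}$. For the other fields, consider the concentric cubes $\al'\subset\al$ at depths $30,60,\dots$ up to $\sqrt\ell$. One of them has energy at most $C\ell^{11/4}$ in its inner layer of thickness $30$. Apply Lemma \ref{screen} to this cube, with $z=0$ and $s=\zeta$, and integrate freely over the beads outside it. These contribute a factor at most $e^{C\zeta\ell^{5/2}}$. Summing over $\al'$ gives \eqref{grounded}.

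Each term of the left side of \eqref{grounded} obeys the same bound. By Stirling's formula, in the neutral case,
\[
\liminf F_\ell\ge2\rho\log\zeta-p_0(\zeta)-2\rho(\log\rho-1),
\]
and we take the supremum over $\zeta$.

Suppose now that $|m^+-m^-|\ge2b\ell^3$ with $b>0$. Let $0\le\chi\le1$ vanish at depth at most $1$, equal $1$ at depth at least $\eps\ell$, and satisfy $|\nabla\chi|\le2/(\eps\ell)$. The probability that at least $b\ell^3$ beads have depth less than $2\eps\ell$ is at most $2^{m^++m^-}(12\eps)^{b\ell^3}$. Outside this event
\[
b\ell^3\le\Big|\int\chi\,q_X\Big|=\Big|\int\nabla\chi\cdot E\Big|\le2\eps^{-1}\ell^{1/2}\|E\|_2,
\]
so that $\cE(\al)\ge c\,b^2\eps^2\ell^5$. Let $\ell\to\infty$ and then $\eps\to0$.
\end{proof}

Since $n!\ge(n/e)^n$, the term of $\Xi_\al$ with given counts is at most $e^{-\Phi(\al)}$, where
\[
\Phi(\al)=\ell^3F_\ell(m_\al^+,m_\al^-)+\sum_{\tau\in\al}\frac{n_\tau}{|\tau|}\Big(\log\frac{n_\tau}{a_\tau}-1\Big).
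\]
Let $\hat I$ and $\hat w$ be the functions $I$ and $w$ computed with $\hat z$. Put $\rho^\sigma=m_\al^\sigma/\ell^3$ and $h(n|\nu)=n\log(n/\nu)-n+\nu\ge0$. Expanding $h$ gives the identity
\begin{equation}\label{Phi}
\Phi(\al)=\ell^3\big[F_\ell+\hat I(\rho^+)+\hat I(\rho^-)\big]+\sum_{\tau\in\al}\frac1{|\tau|}\,h\big(n_\tau\,\big|\,a_\tau\hat w(\rho^\sigma)^{|\tau|}\big),
\end{equation}
where $\sigma$ is the sign of $\tau$. Choosing $w=\rho^{1/N}$ in the definition of $I$, we get
\begin{equation}\label{coercive}
\Phi(\al)\ge c\,m_\al\log(e+m_\al/\ell^3)-C\ell^3 .
\end{equation}
We set $\Psi(\al)=\max\{\Phi(\al)+P^*\ell^3,0\}$.

\begin{proof}[Proof of Proposition \ref{excess}(a), (b)]
Consider any sequence of counts, with $\ga\to0$, such that $\Phi(\al)\le(-P^*+o(1))\ell^3$. By \eqref{coercive} the densities are bounded, and we may assume that they converge. By Lemma \ref{cell} and \eqref{Phi}, both converge to the same minimizer of $g$, the last sum in \eqref{Phi} is $o(\ell^3)$, and $\Phi(\al)/\ell^3\to-P^*$.

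It follows first that $\Phi(\al)\ge\Psi(\al)-(P^*+o(1))\ell^3$ for all counts. By \eqref{coercive} and the inequality $\Psi/2\ge\Psi/\ell$,
\[
\sum_ne^{-\Psi(\al)/2}\le e^{C\ell^2}\sum_ne^{-cm_\al/\ell}\le e^{C\ell^2}(C\ell)^{CM^{3N}}=e^{o(\ell^3)}.
\]
This proves (a) for one cell, and \eqref{cut} extends it to any region. The number of minimizers has played no role so far.

The first bound in (b) follows from \eqref{coercive}. If $\Psi(\al)=o(\ell^3)$, the first paragraph applies. Since $h(n|\nu)\ge(\sqrt n-\sqrt\nu)^2$, the Cauchy--Schwarz inequality then gives $\min_iD_i(\al)=o(\ell^3)$. Thus for each $\eps$ there is $\eps'>0$ such that, for small $\ga$, $\Psi(\al)\le\eps'\ell^3$ implies $\min_iD_i(\al)\le\eps\ell^3$. When $\Psi(\al)>\eps'\ell^3$ we use the first bound.
\end{proof}

\subsection{The Lebowitz--Penrose limit}
\begin{proof}[Proof of Theorem \ref{LPthm}]
Take $z^*=z$. The upper bound follows from Proposition \ref{excess}(a) and \eqref{basic}.

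For the lower bound write $g=f+k$, where $k(\rho)=2I(\rho)-2\rho(\log\rho-1)$. The derivative $k'(\rho)=-2\log(s+Nzw(\rho)^{N-1})$ is decreasing. Let $\rho$ minimize $g$, and define $\zeta$ by $k'(\rho)=-2\log\zeta$. Then $\rho$ maximizes $k(\rho')+2\rho'\log\zeta$ over $\rho'$.

Let $A(m^+,m^-)$ be the integral of $e^{-H}dX$ over the configurations with $m^\pm$ beads of sign $\pm$ in a cell, all at depth larger than $1$. By the definition of $p_0$ there are $m^\pm=O(\ell^3)$ with
\[
\zeta^{m^++m^-}A(m^+,m^-)\ge\exp\{p_0(\zeta)\ell^3-o(\ell^3)\}.
\]
By Lemma \ref{cell}, along a subsequence $m^\pm/\ell^3$ have a common limit $\rho'$. It is positive because $p_0(\zeta)>0$.

In a large cube, keep only the configurations in which every cell is filled in this way, up to a reversal of its signs. By Jensen's inequality, the integral of $e^{-H}$ over them is at least $A(m^+,m^-)$ to the power of the number of cells.

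To bound $W$, form $n_\tau=\lfloor a_\tau w(\rho')^N\rfloor$ chains of each regular type, and leave the other beads as salt. Away from the boundary of the cube, a cell then has $(sw(\rho')+o(1))\ell^3$ salt ions of each sign. The number of such divisions is $\prod_{\al,\sigma}m_\al^\sigma!/\prod_\tau n_\tau!$, salt types included. By Stirling's formula, $W$ is at least $\exp\{-k(\rho')\ell^3-o(\ell^3)\}$ per cell. Hence
\[
\liminf_{\ga\to0}p_\ga\ge p_0(\zeta)-2\rho'\log\zeta-k(\rho')\ge p_0(\zeta)-2\rho\log\zeta-k(\rho)\ge-g(\rho).\qedhere
\]
\end{proof}

\subsection{Cost of a defect}
\begin{proof}[Proof of Proposition \ref{excess}(c)]
Consider one brick, or two bricks with a common face, and divide their cells into two classes $A_1,A_2$. For cells $\al\subset A_1$ and $\al'\subset A_2$, the $a_\tau$ of the chain types with $\al_1=\al$ and $\al_2=\al'$ add up to at least $c\ga^3\ell^6$, by the choice of $\kappa$. Each such type satisfies $|n_\tau-\nu^1_\tau|+|n_\tau-\nu^2_\tau|\ge ca_\tau$. Therefore
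\begin{equation}\label{link}
D_1(A_1)+D_2(A_2)\ge c\,r^{-3}|A_1||A_2|.
\end{equation}

In a brick $B$, let each cell belong to the class $i$ for which $D_i$ is smaller. By \eqref{link}, the smaller class has volume at most $C\sum_{\al\subset B}\min_iD_i(\al)$. Using both bounds of part (b), we obtain for every $\eps>0$
\begin{equation}\label{brick}
\min_iD_i(B)\le\eps r^3+C_\eps\Psi(B).
\end{equation}
Say that $B$ is of kind $i$ if $D_i(B)\le\eps_0r^3$. We fix $\eps_0$ so small that, by \eqref{DN} and \eqref{link}, a brick has at most one kind and bricks of different kinds have no common face. By \eqref{brick}, a brick of neither kind has $\Psi(B)\ge cr^3$.

Suppose that $\Psi(U)\le t\delta^{2/3}S$, where $t$ is a small constant. Then at most $Ct\delta^{2/3}R^2$ bricks of $U$ are of neither kind. They separate the two kinds. By the isoperimetric inequality in $U$, the less frequent kind has at most $Ct^{3/2}\delta R^3$ bricks.

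Let $i$ be the other kind. Apply \eqref{brick} with $\eps=\delta/8$ to the bricks of kind $i$, and the first bound of (b) to all the others. Since $S=L^3/R$, we get
\[
D_i(U)\le\big(\delta/4+Ct^{3/2}\delta+C_\delta/R\big)L^3.
\]
This is at most $\delta L^3$ if $t$ is small, independently of $\delta$, and $R\ge R(\delta)$.
\end{proof}

\section{Finite volume corrections to the pressure}

For a region $\La$, let $\partial_k\La$ be the union of the cells within lattice distance $k$ of both $\La$ and its complement. Fix $i\in\{1,2\}$ and define
\[
b(\La)=|\partial_K\La|+K|\partial_1\La|,\qquad
\Pi(\La)=C_1\big\{D_i(\La\cap\partial_K\La)+\cE(\La\cap\partial_1\La)\big\},
\]
where $C_1$ is fixed in Lemma \ref{glue}. Put $\hat\Xi_\La=\Xi_\La[e^{-\Pi(\La)}]$. We bound $\hat\Xi_\La$ from below for all regions. Applied to the complement of $\La$, this will give a bound from above.

\subsection{Lower bound}
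We use two forms of Shearer's inequality \cite{MT}. Let a finite family of random variables be covered by subfamilies. If the variables are discrete and each is covered at least $k$ times, the entropies of the subfamilies add up to at least $k$ times the total entropy. If each is covered exactly $k$ times, their relative entropies with respect to a product measure add up to at most $k$ times the total relative entropy.

\begin{lemma}\label{shearer}
For every region, $\Xi_\La\ge e^{p|\La|}$. At $z=z_i$, $\ \hat\Xi_\La\ge\exp\{p|\La|-C\delta\,b(\La)\}$.
\end{lemma}

\begin{proof}
Let $Q$ be a large cube and let $k$ be the number of cells of $\La$. Sample the counts and the positions from $\mu_Q$. Give count zero to the types not contained in $Q$, and take the field $E_X$. This defines a random state in every translate $\La+y$, $y\in\ell\mathbb Z^3$.

By the Gibbs variational inequality, $\log\hat\Xi_\La$ is at least the sum of the following terms, computed in $\La+y$:
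\begin{itemize}
\item[(i)] the entropy of the counts;
\item[(ii)] minus the mean relative entropy of the positions, given these counts, with respect to the uniform law;
\item[(iii)] the mean of $\sum_{\text{slots}}|\tau|^{-1}\log(a_\tau^{n_\tau}/n_\tau!)+\sum\log\theta-\cE(\La+y)$;
\item[(iv)] minus the mean of $\Pi(\La+y)$.
\end{itemize}
Likewise $\log Z_Q$ is exactly the sum of (i), (ii) and (iii) for the whole system, with $H$ in place of $\cE$.

We sum over the translates which meet $Q$. Each cell of $Q$ is covered exactly $k$ times, and each type in $Q$ at least $k$ times. So the terms (i) add up to at least $k$ times their value for the whole system. The same is true of (ii): conditioning on all the counts increases the relative entropy, by convexity, and the reference law is then a product over cells. It is also true of (iii), because $\log\theta\le0$, a chain lies in at most $k$ translates, and the energy density is nonnegative.

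Divide by the number of translates and let $Q$ grow. We obtain
\begin{equation}\label{sh}
\log\hat\Xi_\La\ge p|\La|-C_1|\partial_K\La|\limsup_Q\frac{\mu_Q(D_i(Q))}{|Q|}-C_1|\partial_1\La|\limsup_Q\frac{\mu_Q(H)}{|Q|}.
\end{equation}
The same computation without $\Pi$ gives $\Xi_\La\ge e^{p|\La|}$.

It remains to bound the two averages. By Jensen's inequality, \eqref{basic} and Proposition \ref{excess}(a), for $Q$ large,
\[
\mu_Q(H)\le C|Q|,\qquad\mu_Q(\Psi(Q))\le o(1)|Q|.
\]
As $|\partial_1\La|\le b(\La)/K$, the last term of \eqref{sh} is $o(1)b(\La)$. By Proposition \ref{excess}(b), the mean of $\sum_\al\min_jD_j(\al)$ is $o(1)|Q|$.

Take $i=1$ and $z$ slightly smaller than $z_1$. By \eqref{zi} and convexity, the mean of $\cN(Q)/|Q|$ is asymptotically at most $\eta_1+3\delta$. By \eqref{DN}, the cells with $D_2<D_1$ then have mean total volume at most $C\delta|Q|$. On these cells we use $D_1\le C(\ell^3+\Psi)$, and we find $\mu_Q(D_1(Q))\le C\delta|Q|$. Insert this in \eqref{sh} and let $z\uparrow z_1$. The case $i=2$ is the same, with $z\downarrow z_2$.
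\end{proof}

\subsection{Gluing}
\begin{lemma}\label{glue}
The constant $C_1$ can be chosen so that the following holds. Let a cube $Q$ be divided into two regions $\La_1,\La_2$, and let $Q^+$ be $Q$ enlarged by one layer of cells. Then
\[
Z_{Q^+}\ge\hat\Xi_{\La_1}\,\hat\Xi_{\La_2}\exp\{-o(1)\,b(\La_1)-C\,b(Q)\}.
\]
\end{lemma}

\begin{proof}
Take a state in each region and write $\nu_\tau=\nu^i_\tau$. Let $\cT$ be the set of chain types which have slots both inside and outside some $\La_j$. Denote by $n_\tau^{(j)}$ the count of $\tau$ in $\La_j$, when $\tau$ has a slot there.

If $\tau\in\cT$ is regular and contained in $Q$, put $n_\tau=\min_jn_\tau^{(j)}$. Otherwise put $n_\tau=0$, and call $\tau$ discarded. Join the beads numbered $1,\dots,n_\tau$ in the slots of $\tau$ into chains. Turn the remaining beads of these slots into salt ions. No bead is moved, and for fixed counts this renumbering preserves the uniform law of the positions. The result is a configuration of chains and salt in $Q$.

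Let $d_\tau=\sum_j|n^{(j)}_\tau-\nu_\tau|+\nu_\tau\mathbf 1\{\tau\text{ discarded}\}$, and put
\[
\mathcal D=\sum_jD_i(\La_j\cap\partial_K\La_j)+o(1)\,b(\La_1)+C\,b(Q).
\]
The slots in $\La_j$ of the types in $\cT$ lie in $\partial_K\La_j$. Irregular types have total weight $o(\ell^3)$ per cell, and types leaving $Q$ lie in $\partial_KQ$. Hence $\sum_{\cT}d_\tau\le\mathcal D$. We claim that the operation reduces the weight, Boltzmann factor apart, by a factor at most $e^{C\mathcal D}$.

First, lowering a count from $n'$ to $n_\tau$ divides $a_\tau^{n'}/n'!$ by $\prod_{n_\tau<t\le n'}(a_\tau/t)$. Note that $a_\tau\le C\nu_\tau$. If $n_\tau\ge\nu_\tau/2$, the product is at most $C^{n'-n_\tau}\le e^{Cd_\tau}$. Otherwise $\nu_\tau\le2d_\tau$, and the product is at most $e^{a_\tau}\le e^{Cd_\tau}$.

Second, the new chains are regular, so their factors $\theta$ cost at most $o(1)\sum(\nu_\tau+d_\tau)$ in the exponent. The sum is over the types in $\cT$ which are not discarded, and the cost is at most $\mathcal D$.

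Third, adding $k$ salt ions to a cell $\al$ multiplies the salt weights by at least $\exp\{-Ck\log(e+m_\al/\ell^3)\}$. If $m_\al\le2\sum_{\tau\in\al}\nu_\tau$, the logarithm is bounded, and $k$ is at most the sum of the $d_\tau$ over the slots of $\cT$ in $\al$. Otherwise $k\le m_\al\le2\sum_{\tau\in\al}|n_\tau^{(j)}-\nu_\tau|$, and the cost is at most $CD_i(\al)$. This proves the claim.

The old counts are determined by the new ones and by the $n^{(j)}_\tau$ with $\tau\in\cT$. Since $\sum_{n\ge0}e^{-|n-\nu|}\le3$, a further factor $e^{-\mathcal D}9^{-\#\cT}$ compensates for this multiplicity. Here $\#\cT\le CM^{3N}\ell^{-3}(b(\La_1)+b(Q))$, which is negligible.

Finally, by Lemma \ref{screen}(a), we obtain a lower bound for $Z_{Q^+}$ by summing over the configurations in $Q$ with $\cB(X)$ in place of $e^{-H(X)}$. By Lemma \ref{screen}(b), for any admissible fields in the two regions,
\[
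-\log\cB(X)\le\sum_j\big\{\cE(\La_j)+C\cE(\La_j\cap\partial_1\La_j)\big\}+C\ell^{-1}\big(b(\La_1)+b(Q)\big).
\]
If $C_1$ is large, $\Pi(\La_1)+\Pi(\La_2)$ dominates all the losses which depend on the states.
\end{proof}

\subsection{Upper bound}
\begin{proof}[Proof of Theorem \ref{surface}]
The first assertion is in Lemma \ref{shearer}. Let $z=z_i$, and let $\La$ be any region. In a large cube $Q$, let $\La_1$ consist of $k$ translates of $\La$, placed periodically at mutual lattice distance larger than $2K$. Put $\La_2=Q\setminus\La_1$. Then
\[
\hat\Xi_{\La_1}=\hat\Xi_\La^{\,k},\qquad b(\La_1)=k\,b(\La),\qquad b(\La_2)\le k\,b(\La)+b(Q).
\]
Apply Lemma \ref{glue}, and Lemma \ref{shearer} to $\La_2$. As $Q$ grows, $k$ is proportional to $|Q|$, while $b(Q)$ and $\log Z_{Q^+}-p|Q|$ are negligible compared with $|Q|$. Dividing the logarithms by $k$, we obtain
\begin{equation}\label{upper}
\hat\Xi_\La\le\exp\{p|\La|+C_3\delta\,b(\La)\}
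\end{equation}
for a constant $C_3$.

Now let $\La$ be a domain. For integers $K\le t\le RM-K$, let $\La_t$ be the union of the cells at lattice distance larger than $t$ from $\La^c$. For large $R$ there are at least $RM/2$ values of $t$. For $k\le K$, the sets $\partial_k\La_t$ lie in the blocks of $\partial\La$, and a cell belongs to at most $2k$ of them. If $\Theta=i$ on $\partial\La$, averaging over $t$ therefore shows that some $t$ satisfies
\[
\Pi(\La_t)+C_3\delta\,b(\La_t)\le C(\delta+M^{-1})\,S\,\#\partial\La.
\]
Use \eqref{cut}, then \eqref{upper} in $\La_t$ and Proposition \ref{excess}(a) in $\La\setminus\La_t$. This gives
\[
Z^i_\La\le RM\exp\big\{p|\La|+C(\delta+M^{-1})S\,\#\partial\La+o(1)L^3\,\#\partial\La\big\}.
\]
Since $L^3=RS$ with $R$ fixed, the theorem follows.
\end{proof}

\section{Peierls estimates and density gap}

We begin with the weight of a union $\Ga$ of contours. The restriction of the state to $\Ga$ still contains $c\#\Ga$ disjoint defects. Indeed, all the neighbours of a block with $\cE>C_0L^3$ are incorrect, so its energy is unchanged.

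Sum over the set $A$ of blocks with $\cE>C_0L^3$. Each of them has weight at most $e^{-L^3}\le e^{pL^3-S}$. By Proposition \ref{excess}(c), $\Psi(\Ga\setminus A)\ge c\delta^{2/3}S\,(c\#\Ga-\#A)$. Using \eqref{cut} and Proposition \ref{excess}(a), we get
\begin{equation}\label{peierls}
\Xi_\Ga[\text{at least }c\#\Ga\text{ disjoint defects}]\le\exp\{p|\Ga|-2\cK\#\Ga\},
\end{equation}
where $\cK=c_2\delta^{2/3}S$ and $c_2>0$ is a constant. Let $C_2$ exceed by $1$ the constant of Theorem \ref{surface}. We take $\delta$ so small that $26\,C_2\delta S\le\cK/2$.

We also need to pass from phase indicators to densities. By \eqref{DN} and Proposition \ref{excess}(b), if $\Theta\ne i$ on at most $\eps\#\La$ blocks and $\Psi(\La)\le\eps|\La|$, then
\begin{equation}\label{dens}
\big|\cN(\La)-\eta_i|\La|\big|\le(2\delta+C\eps)|\La|.
\end{equation}
By Proposition \ref{excess}(a), for fixed $\eps$ and small $\ga$,
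\begin{equation}\label{bigPsi}
\Xi_\La[\Psi(\La)>\eps|\La|]\le\exp\{p|\La|-\eps|\La|/3\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{stable}]
We argue by induction on $n=\#\La$, for both values of $i$. The empty domain has $Z^i=1$. Put $\bar Z=\max\{Z^i_\La,\cU_\La\}$.

Let $\cG$ be a nonempty family of sets of blocks, and consider the event that all of them are external contours. Cut $\La$ into the sets $\Ga\in\cG$, the bounded components of their complements, and the exterior part $\La\setminus\bigcup_{\Ga\in\cG}V(\Ga)$.

The boundary of a bounded component is connected and consists of correct blocks, so $\Theta$ is constant and nonzero on it. On the boundary of the exterior part $\Theta=i$. No contour in one of these pieces encloses a block outside that piece. For the exterior part, this is because the members of $\cG$ are external. So each piece contributes a partition function $Z^j$ to which the induction hypothesis applies.

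The cuts create at most $26\#\Ga$ new boundary blocks for each $\Ga$, and there are at most $2^{26\#\Ga}$ choices of the values $j$. By \eqref{cut} and \eqref{peierls},
\begin{equation}\label{family}
Z^i_\La[\text{all }\Ga\in\cG\text{ are external contours}]\le\bar Z\prod_{\Ga\in\cG}e^{-\cK\#\Ga}.
\end{equation}
This also holds, trivially, when $\cG$ is empty.

Since $V(\Ga)\subset\La$, isoperimetry gives $\#V(\Ga)\le Cn^{1/3}\#\Ga$. Choose $t=c\,\cK n^{-1/3}$ so that $t\#V(\Ga)\le\cK\#\Ga/2$. Let $\mathcal V$ be the sum of $\#V(\Ga)$ over the external contours. We expand $e^{t\mathcal V}=\prod_\Ga\{1+(e^{t\#V(\Ga)}-1)\}$ and use \eqref{family} with $e^x-1\le xe^x$. This yields
\[
Z^i_\La[e^{t\mathcal V}]\le\bar Z\exp\Big\{t\sum_{\Ga\subset\La}\#V(\Ga)\,e^{-\cK\#\Ga/2}\Big\}\le\bar Z\,e^{o(1)tn},
\]
where the sum is over connected sets and we used $\cK\to\infty$. Every block with $\Theta\ne i$ is counted in $\mathcal V$. Chebyshev's inequality now gives \eqref{impure}, with $\bar Z$ in place of $\cU_\La$.

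Take $\eps=c\delta$ so small that the right side of \eqref{dens} is at most $3\delta|\La|$. By the bound just obtained and \eqref{bigPsi}, the states with $|\cN(\La)-\eta_i|\La||>3\delta|\La|$ have weight at most $\bar Z/4+\cU_\La/4$.

For the remaining states we change the activity from $z$ to $z_i$. Let $\eta_i'$ be the subgradient at $z_i$ given in \eqref{zi}. If $i=1$, then $z\ge z_1$ and $\cN(\La)\le\eta_1'|\La|$. If $i=2$, then $z\le z_2$ and $\cN(\La)\ge\eta_2'|\La|$. In both cases, by convexity,
\[
(z/z_i)^{\cN(\La)}\le(z/z_i)^{\eta_i'|\La|}\le\exp\{(p_\ga(z,s)-p_\ga(z_i,s))|\La|\}.
\]
The indicator $\Theta$ does not depend on $z$. By Theorem \ref{surface}, these states thus have weight at most $\cU_\La/4$.

Altogether $Z^i_\La\le\bar Z/4+\cU_\La/2$. As $Z^i_\La$ is finite, it follows that $\bar Z=\cU_\La$, which proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
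Let $\Ga_0$ be the union of the contours which contain a block of $\partial Q$. There are at most $e^{C(n^2+k)}$ possible sets $\Ga_0$ with $k$ blocks.

Each component $U$ of $Q\setminus\Ga_0$ has a connected complement in the whole lattice of blocks. Its boundary is therefore connected, and consists of correct blocks. So $U$ contributes a partition function $Z^j_U$. By Theorem \ref{stable} and \eqref{peierls}, a given $\Ga_0$ has weight at most
\begin{equation}\label{G0}
\exp\{p|Q|+6C_2\delta Sn^2-\cK\#\Ga_0\}.
\end{equation}
Summing over $\Ga_0$ gives the first assertion.

Put $\eps=\delta^{1/6}$. The states with $\#\Ga_0\ge\eps n^2$ have total weight at most
\begin{equation}\label{small}
\exp\{p|Q|+(C\delta-c\delta^{5/6})Sn^2\}.
\end{equation}
Suppose next that $\#\Ga_0<\eps n^2$. By the isoperimetric inequality in $Q$, the components with at most $n^3/2$ blocks contain altogether at most $C\eps^{3/2}n^3$ blocks. Hence one component $U$ contains at least $(1-C\eps)n^3$ blocks.

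Let $j$ be the value of $\Theta$ on $\partial U$. If $\Theta\ne j$ on at least $\eps\#U$ blocks of $U$, then \eqref{impure} improves \eqref{G0} by a factor $\exp\{-c\delta^{5/6}Sn^2\}$. These states also have total weight bounded by an expression of the form \eqref{small}.

For small $\delta$, both \eqref{small} and \eqref{bigPsi} are negligible compared with $e^{p|Q|}$ as $n\to\infty$. In all the remaining states, \eqref{dens} gives $|\cN(Q)-\eta_j|Q||\le C\eps|Q|$.
\end{proof}

\appendix

\section{The mean field model}

We prove Theorem \ref{mf}. The argument rests on the following condition on the electrolyte:
\begin{equation}\label{crit}
\frac{p_0(\zeta_2)}{p_0(\zeta_1)}>\Big(\frac{\zeta_2}{\zeta_1}\Big)^{N/(N-1)}\qquad\text{for some }0<\zeta_1<\zeta_2 .
\end{equation}

\begin{lemma}
Condition \eqref{crit} implies the conclusion of Theorem \ref{mf}.
\end{lemma}

\begin{proof}
Put $\vartheta=1-1/N$. At $s=0$, $g(\rho)$ equals $f(\rho)-2\vartheta\rho\log\rho$ plus a multiple of $\rho$. If $g$ were convex, then $g(0)=0$ would give, for $k\ge1$,
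\[
f(\rho/k)\le k^{-1}\{f(\rho)-2\vartheta\rho\log k\}.
\]
Taking Legendre transforms, we would get $p_0(\zeta k^{-\vartheta})\ge p_0(\zeta)/k$, contrary to \eqref{crit}.

So, at $s=0$, there is a point $\bar\rho$ at which $g$ lies strictly above its convex envelope. Changing $z$ adds a linear function to $g$, hence $\bar\rho$ is never a minimizer. All minimizers are below $\bar\rho$ at some small $z'$, and above $\bar\rho$ at some large $z''$.

The function $g$ is continuous in $(\rho,z,s)$, and coercive in $\rho$ locally uniformly in $(z,s)$. These three properties therefore persist on $[z',z'']$ for $s<s_0$. The set of $z$ with a minimizer below $\bar\rho$, and the set of $z$ with a minimizer above $\bar\rho$, are closed, nonempty and cover $[z',z'']$. They meet at some $z^*$, where $g$ has at least two minimizers.

It remains to exclude a third one. The number $I(\rho)$ is the minimum of $x(\log(x/z)-1)+y(\log(y/s)-1)$ over $x,y\ge0$ with $Nx+y=\rho$. Thus $P$ is convex in $(\log z,\log s)$, and each minimizer $\rho$ provides the subgradient $(2zw(\rho)^N,2sw(\rho))$. These points lie on a strictly convex curve. If there are three minimizers, the subdifferential of $P$ has nonempty interior. Subdifferentials at distinct points have disjoint interiors, so this happens for at most countably many $(z,s)$.
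\end{proof}

\begin{proof}[Proof of \eqref{crit} in case (a)]
Let $h_1>0$ be the energy of a single bead. We show that
\begin{equation}\label{DH}
\limsup_{\zeta\to0}\frac{p_0(\zeta)}\zeta\le2e^{-h_1}<\frac{p_0(\zeta_2)}{\zeta_2}\qquad\text{for some }\zeta_2 .
\end{equation}
Then $p_0(\zeta_2)/p_0(\zeta_1)>\zeta_2/\zeta_1$ for some $\zeta_1<\zeta_2$, and \eqref{crit} holds for all large $N$.

Let $Q_k$ be a cube of side $k$, and let $H_k(X)$ be the infimum of $\cE(Q_k)$ over admissible fields. Cutting space into such cubes gives
\[
p_0(\zeta)\le k^{-3}\log\int_{Q_k}dX\,\zeta^{|X|}e^{-H_k(X)}=2\zeta k^{-3}\int_{Q_k}e^{-H_k(\{x\})}dx+O_k(\zeta^2).
\]
By weak lower semicontinuity, $H_k(\{x\})\to h_1$ as the distance from $x$ to the boundary grows. Letting $k\to\infty$ gives the first inequality in \eqref{DH}.

For the second, fill a tiling by cubes of side $k$ with independent samples of $\mu_{Q_k}$. For small $\zeta$ the density of beads is everywhere at most $2\zeta$. The mean Coulomb interaction between different cubes vanishes, and their mean repulsion is at most $2u\zeta^2$ per unit volume. Jensen's inequality gives $p_0(\zeta)\ge k^{-3}\log Z_{Q_k}-2u\zeta^2$. With $\zeta'=\zeta e^{-h_1}$,
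\[
\log Z_{Q_k}=2\zeta'k^3+2\zeta'^2\iint_{Q_k^2}\big(e^{-u\,\varphi*\varphi}\cosh(\lambda v)-1\big)(x-y)\,dx\,dy+O_k(\zeta^3).
\]
Here $v$ is the Coulomb potential between two beads, equal to $1/(4\pi|x|)$ for $|x|\ge2$. Since $\cosh t-1\ge t^2/2$, the double integral is at least $ck^4-Ck^3$. For large $k$ and small $\zeta$ we obtain $p_0(\zeta)>2\zeta'$.
\end{proof}

\begin{proof}[Proof of \eqref{crit} in case (b)]
In this proof the constants depend only on $u$ and $\varphi$, and $\lambda\ge1$.

By Fourier transform, two opposite beads at distance $t$ have Coulomb energy at most $C\lambda t^2$. Keeping the empty configuration and the pairs with $t\le\lambda^{-1/2}$ in a unit cube, supermultiplicativity gives $p_0(1)\ge c\lambda^{-3/2}$.

Next, join two beads if their distance is at most $2$. By Gauss' law, an isolated bead carries field energy at least $c_3\lambda$ in its unit ball, and these balls are disjoint. Drop the rest of the energy. Then bound $Z$ by the exponential of the sum of the weights of the clusters, and each cluster by a sum over its spanning trees. With $v_2$ the volume of the ball of radius $2$, this gives
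\[
p_0(\zeta)\le2\zeta e^{-c_3\lambda}+\sum_{k\ge2}\frac{k^{k-2}}{k!}(2\zeta)^kv_2^{k-1}.
\]
At $\zeta_1=e^{-c_3\lambda}$ the right side is at most $C\zeta_1^2$, for large $\lambda$. Hence $p_0(1)/p_0(\zeta_1)\ge c\lambda^{-3/2}\zeta_1^{-2}>\zeta_1^{-3/2}$. This is \eqref{crit} with $\zeta_2=1$, for every $N\ge3$.
\end{proof}

\section{Screening}

Let $\La_1,\La_2$ be disjoint finite unions of unit lattice cubes, with $\La_2$ possibly empty. Let $T$ and $T^+$ be the unions of the unit cubes within distance $3$, respectively $20$, of their boundaries. For a configuration $X$ in $\La=\La_1\cup\La_2$, put
\[
\cB(X)=2^{-|X\cap T|}\int_TdY\,(s/2)^{|Y|}e^{-H(X\cup Y)}.
\]

\begin{lemma}\label{screen}
{\rm(a)} $\int_\La dX\,W(X)\cB(X)\le Z_{\La\cup T}$.

{\rm(b)} Let $X_j=X\cap\La_j$, let $E_j$ be admissible for $X_j$ in $\La_j$, and let $\cE_j$ be the corresponding energy. Then
\[
-\log\cB(X)\le\sum_j\cE_j(\La_j)+C\sum_j\cE_j(\La_j\cap T^+)+C|T|.
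\]
\end{lemma}

\begin{proof}
(a) Inside $T$, regard the salt as two species of activity $s/2$, and let $Y$ be the second species. Halving the activity in $T$ multiplies each term of $W(X)$ by at least $2^{-|X\cap T|}$.

(b) Put $\mathcal R=\sum_j\cE_j(\La_j\cap T^+)$. Since $\varphi$ is continuous and $\varphi(0)>0$, a unit cube of $\La_j$ containing $k$ beads carries repulsive energy at least $ck^2$. Hence $|X\cap T|\le C(|T|+\mathcal R)$. For the same reason, the squared $L^2$ norms of $\varrho_{X_j}$ and $q_{X_j}$ within distance $10$ of the boundaries are at most $C\mathcal R$.

Let $0\le\chi_j\le1$ be $1$-Lipschitz, equal to $0$ within distance $1$ of $\La_j^c$ and to $1$ beyond distance $2$. The field $E=\sum_j\chi_jE_j$ satisfies in all of $\R^3$
\[
\dv E=q_X+\xi,\qquad\xi=\sum_j\big\{(\chi_j-1)q_{X_j}+\nabla\chi_j\cdot E_j\big\}.
\]
The function $\xi$ is supported in $T$, and $\|\xi\|_2^2\le C\mathcal R$. We shall reproduce this extra charge with salt ions.

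For a unit cube $x\subset T$ put $\xi_x=\int_x\xi$. Let $Y$ be the Poisson process which has, in $x$, intensity $|\xi_x|$ and the sign of $\xi_x$. By Jensen's inequality,
\[
-\log\int_TdY\,(s/2)^{|Y|}e^{-H(X\cup Y)}\le\sum_x|\xi_x|\Big(\log\frac{2|\xi_x|}s-1\Big)+\Ex H(X\cup Y).
\]
The sum is at most $C(|T|+\mathcal R)$. Let $\bar q$ and $\bar\varrho$ be the means of $q_Y$ and $\varrho_Y$. Then $\Ex H(X\cup Y)$ equals the energy \eqref{H} of the densities $q_X+\bar q$ and $\varrho_X+\bar\varrho$, plus the self-energy of one bead times $\sum_x|\xi_x|$.

The function $\xi_x\,\varphi*\mathbf 1_x-\xi\mathbf 1_x$ has integral zero, and is supported in the cube of side $3$ concentric with $x$. Solving the Neumann problem in that cube, we write it as the divergence of a field supported there, with norm at most $C\|\xi\|_{L^2(x)}$. The sum $E'$ of these fields satisfies $\dv E'=\bar q-\xi$ and $\|E'\|_2^2\le C\mathcal R$, and it is supported in $T^+$. Thus $\dv(E+E')=q_X+\bar q$, and the Coulomb energy is at most
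\[
\frac\lambda2\|E+E'\|_2^2\le\frac\lambda2\sum_j\int_{\La_j}|E_j|^2+C\mathcal R.
\]

Finally, at distance larger than $10$ from the boundaries, $\varrho_X+\bar\varrho$ equals $\varrho_{X_j}$ in $\La_j$ and vanishes outside $\La$. Within that distance its squared norm is at most $C\mathcal R$. Adding up these bounds proves (b).
\end{proof}

\end{document}
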